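\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\fl}[1]{\lfloor #1\rfloor}
\newcommand{\cl}[1]{\lceil #1\rceil}

\begin{document}

\title{Approximate additive relations in typical powers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for almost every real $c>1$, the asymptotic formula in Waring's problem for the numbers $\fl{x^c}$ holds with $O(c^{3/2})$ summands. Previous methods require at least a constant multiple of $c^2$. The same bound holds for $\fl{(x+\theta)^c}$ when $c$ is any fixed large exponent, possibly an integer, and $\theta$ lies outside a null set. These results follow from an essentially optimal count of the solutions to Diophantine inequalities in $c$-th powers. In particular, for almost every $c$, the $k$-fold additive energy of $\{\fl{x^c}:x\le N\}$ satisfies the conjectured bound $O(N^{k+\eps}+N^{2k-c+\eps})$ for all $k$ outside a range $c^{2/3}\ll k\ll c^{3/2}$. The main argument regards a sum of powers as a curve parameterised by the exponent, and combines Vinogradov's mean value theorem with a Kakeya estimate of Zahl.
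\end{abstract}

\maketitle

\section{Introduction}

Let $c>1$ be a real number and let $s$ be a positive integer. We write $R_{s,c}(n)$ for the number of solutions in positive integers to
\[
\fl{x_1^c}+\dots+\fl{x_s^c}=n.
\]
When $c$ is not an integer and $s$ is large enough, there is some $\eta>0$ such that
\begin{equation}\label{asymptotic}
R_{s,c}(n)=\frac{\Gamma(1+1/c)^s}{\Gamma(s/c)}\,n^{s/c-1}\bigl(1+O(n^{-\eta})\bigr).
\end{equation}
The problem is to decide how large $s$ has to be. Our main result is that, for typical $c$, a subquadratic number of summands is enough.

\begin{theorem}[Waring's problem for typical exponents]\label{waring}
For almost every $c>1$, the asymptotic formula \eqref{asymptotic} holds for all $s\ge 80\cl{\sqrt c}^3$.
\end{theorem}

Our notation is collected in Section \ref{notation}.

The problem goes back to Segal \cite{Seg}, who needed a number of summands exponential in $c$. Deshouillers \cite{Des} obtained the asymptotic formula with $O(c^3\log c)$ summands, and Arkhipov and Zhitkov \cite{AZ} with $O(c^2\log c)$. Using the resolution of the main conjecture in Vinogradov's mean value theorem \cite{BDG,Woo}, Poulias \cite{Pou} proved the underlying mean value estimate, and the asymptotic formula for the associated inequality, with about $4c^2$ variables. For integer exponents the corresponding bound is $(1+o(1))c^2$; see \cite{Bou,Woo}. These bounds are quadratic because Vinogradov's system of degree $d$ has $d(d+1)$ variables at its critical point. To our knowledge, no bound $o(c^2)$ was previously known for any unbounded set of exponents. We have not optimised the constant $80$, and our bound is smaller than $4c^2$ once $c\ge500$.

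One can also fix the exponent and vary the arithmetic progression containing the variables. This allows integer exponents.

\begin{theorem}[Shifted powers]\label{shifts}
Let $c>1$ be any real number other than an integer smaller than $72$. For almost every $\theta\in[0,1]$ and all $s\ge80\cl{\sqrt c}^3$, the number of solutions in positive integers to
\[
\fl{(x_1+\theta)^c}+\dots+\fl{(x_s+\theta)^c}=n
\]
is given by the right-hand side of \eqref{asymptotic}.
\end{theorem}

Sums of shifted integer powers were studied by Chow \cite{Cho} and Biggs \cite{Big}. Their asymptotic formulae for the associated inequality only need one shift to be irrational, but use at least $c^2$ variables. In Theorems \ref{waring} and \ref{shifts} all of the summands share a single parameter. Averages over that parameter therefore do not factorise, and this is the source of the difficulty.

Theorem \ref{waring} is deduced from a result on Diophantine inequalities. Harrison \cite{Har} used o-minimal point counting to show that the equation
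\[
n_1^c+\dots+n_k^c=m_1^c+\dots+m_k^c
\]
has $(k!+o(1))N^k$ solutions in $\{1,\dots,N\}$ for every irrational $c$, and asked for an extension to inequalities \cite[Section 1.2]{Har}. If the two sides may differ by $N^{c-a}$, and the variables lie in $(N,2N]$, then one expects $O(N^{k+\eps}+N^{2k-a+\eps})$ solutions. Robert and Sargos \cite{RS} proved this for $k=2$. For larger $k$, the methods behind \cite{Pou} give the expected bound when $k\gg a^2$. We prove the following in Section \ref{inequalities}.

\begin{theorem}[Approximate additive relations]\label{relations}
For almost every real $c$, the following statements hold for all $a>1$, $K\ge1$ and $\eps>0$.
\begin{enumerate}[(i)]
\item Let $s\ge78\cl{\sqrt a}^3$, and let $\lambda_1,\dots,\lambda_s$ be non-zero real numbers. Uniformly in $y\in\R$, the inequality
\[
|\lambda_1n_1^c+\dots+\lambda_sn_s^c-y|\le KN^{c-a}
\]
has $O(N^{s-a+\eps})$ integer solutions with $N<n_i\le2N$.
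\item Let $k\ge2$ and $a\ge3k^{3/2}$. The inequality
\[
|n_1^c+\dots+n_k^c-m_1^c-\dots-m_k^c|\le KN^{c-a}
\]
has $O(N^{k+\eps})$ integer solutions with $N<n_i,m_i\le2N$.
\end{enumerate}
\end{theorem}

Both bounds are optimal up to the factor $N^\eps$. For (i) this follows by averaging over $y$, and for (ii) by counting diagonal solutions. Taking $a=c$ gives the analogue of Hooley's Hypothesis K$^*$ for all moments outside an intermediate range.

\begin{corollary}[Additive energy]\label{energy}
For almost every $c>1$ and every $\eps>0$, we have
\[
\int_0^1\Bigl|\sum_{x\le N}e(\alpha\fl{x^c})\Bigr|^{2k}d\alpha\ll N^{k+\eps}+N^{2k-c+\eps}
\]
whenever the positive integer $k$ satisfies $k\le(c/3)^{2/3}$ or $k\ge39\cl{\sqrt c}^3$.
\end{corollary}

Exact relations among typical powers are constrained by the Schanuel property of Bays, Kirby and Wilkie \cite{BKW}, which Adiprasito and Buci\'c \cite{AB} recently applied to unit distances. That property gives no quantitative information on inequalities. Closer to our setting is the work of Technau and Yesha \cite{TY}, who averaged over $c$ to study correlations of $n^c$ modulo one. They treat correlations of order $k$ when $c\gg k^2$, using a repulsion principle for successive derivatives in $c$. A similar idea appears in the proof of Theorem \ref{relations}(ii). Part (i), which is the main point of this paper, needs a different argument.

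\subsection{Outline of the paper}

Section \ref{preliminaries} states the results that we quote. Among them is Zahl's Kakeya estimate for curves \cite{Zah}. It belongs to a line of work on restricted projections that includes \cite{PYZ} and \cite{GGW}.

The idea behind Theorem \ref{relations}(i) is as follows. Suppose that $a=b^2$ for an integer $b$, and put $\delta=N^{-b^2}$. A tuple $(n_1,\dots,n_m)$ determines the function
\[
c\longmapsto (n_1/N)^c+\dots+(n_m/N)^c.
\]
On an interval of length $N^{-b}$, this function is within $O(\delta)$ of a polynomial of degree $b-1$. If two such polynomials are close, then the two tuples satisfy several simultaneous inequalities, one for each derivative in $c$. These inequalities together carry the required amount of information, even if each is only used to precision $N^{-O(b)}$. At that precision, Vinogradov's mean value theorem needs only $m=O(b^2)$ variables. In Section \ref{jets} we use this to show that the polynomials do not concentrate in any small ball.

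Zahl's theorem then shows that, for most $c$, the distribution of the sum at scale $\delta$ is essentially bounded in $L^{b/(b-1)}$. The Hausdorff--Young inequality converts this into a mean value estimate with $mb=O(b^3)$ variables. This is carried out in Section \ref{inequalities}, for a general one-parameter family of phases. Section \ref{circle} applies the circle method to prove Theorem \ref{waring}, and Section \ref{shifted} proves Theorem \ref{shifts}.

\subsection{Further questions}

\begin{enumerate}[(1)]
\item (Linear bounds) Corollary \ref{energy} should hold for every $k$. This would give \eqref{asymptotic} with about $2c$ summands. The Lebesgue exponent in Zahl's theorem is sharp, so a linear bound would seem to need more information on the polynomials than non-concentration.
\item (Individual exponents) Our method does not identify any particular $c$ for which Theorem \ref{waring} holds, and says nothing about $\theta=0$ in Theorem \ref{shifts}. Can the exceptional sets be shown to have Hausdorff dimension zero?
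\item (Paucity) In the range of Theorem \ref{relations}(ii), is the number of non-diagonal solutions $o(N^k)$?
\end{enumerate}

\subsection{Notation and conventions}\label{notation}

We write $e(x)=e^{2\pi ix}$, and $\|x\|$ for the distance from $x$ to the nearest integer. The norm $|\cdot|$ on $\R^j$ is the supremum norm. ``Almost every'' refers to Lebesgue measure. The letter $\eps$ denotes an arbitrarily small positive number, whose value may change from line to line. Implied constants may depend on $\eps$ and on fixed data such as exponents, coefficients, numbers of variables and phase functions. They never depend on $n$, $N$, or the parameter $\tau$ used below. We assume throughout that $N$ is a large integer.

\section{Preliminaries}\label{preliminaries}

\subsection{Concentration functions}

For a random vector $Y$ in $\R^j$, put
\[
Q(Y,\delta)=\sup_{y\in\R^j}\PP(|Y-y|\le\delta).
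\]
Adding an independent vector to $Y$ does not increase $Q$. Multiplying $\delta$ by a constant changes $Q$ by at most a constant factor. If $\chi(\xi)=\E e(\xi\cdot Y)$, and $Y'$ is an independent copy of $Y$, then
\begin{align}
Q(Y,\delta)&\ll\delta^j\int_{|\xi|\le1/\delta}|\chi(\xi)|\,d\xi,\label{esseen}\\
\delta^j\int_{|\xi|\le1/\delta}|\chi(\xi)|^2\,d\xi&\ll\PP(|Y-Y'|\le\delta).\label{converse}
\end{align}
The first bound is Esseen's inequality. Both follow by majorising the indicator function of a cube by a product of Fej\'er kernels.

\subsection{Mean values and exponential sums}

\begin{theorem}[Vinogradov's mean value theorem \cite{BDG,Woo}]\label{vmvt}
Let $k=d(d+1)/2$. Uniformly in $h_1,\dots,h_d$, the system
\[
\sum_{\nu=1}^k(m_\nu^i-m_{k+\nu}^i)=h_i\qquad(1\le i\le d)
\]
has $O(M^{k+\eps})$ solutions in $\{1,\dots,M\}$.
\end{theorem}

The next statement is the discrete form of the decoupling theorem of \cite{BDG}, for curves with non-vanishing torsion; see \cite[Section 3]{GLYZ} for the passage from the moment curve to general curves. We use it only for Theorem \ref{relations}(ii).

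\begin{theorem}[Decoupling]\label{decoupling}
Let $\Phi:[1,4]\to\R^j$ be smooth, with $\det(\Phi',\dots,\Phi^{(j)})$ nowhere zero, and let $2k\le j(j+1)$. Then
\[
\Bigl|\sum_{\nu=1}^k\bigl(\Phi(n_\nu/N)-\Phi(n_{k+\nu}/N)\bigr)\Bigr|\le N^{-j}
\]
has $O(N^{k+\eps})$ integer solutions with $N<n_\nu\le4N$.
\end{theorem}

\begin{theorem}[Derivative tests]\label{derivative}
Let $F$ be a smooth real function on $[N,2N]$ with $|F^{(k)}|\asymp\lambda$, and let $S=\sum_{N<n\le2N}e(F(n))$. If $k=2$, then $S\ll N\lambda^{1/2}+\lambda^{-1/2}$. If $k\ge3$, then
\[
S\ll N^{1+\eps}\Bigl(\lambda^{\frac1{k(k-1)}}+N^{-\frac1{k(k-1)}}+N^{-\frac2{k(k-1)}}\lambda^{-\frac2{k^2(k-1)}}\Bigr).
\]
\end{theorem}

The first estimate is van der Corput's, and the second is due to Heath-Brown \cite[Theorem 1]{HB}.

\subsection{A Kakeya estimate for polynomial curves}

Fix $D\ge1$ and $R\ge1$. Let $\mathcal P$ be the set of real polynomials of degree at most $D$ with coefficients in $[-R,R]$, and put $p=(D+1)/D$. In the terminology of \cite{Zah}, the family $\mathcal P$ is uniformly smooth and forbids $D$-th order tangency. The following is therefore a special case of \cite[Theorem 1.7]{Zah}.

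\begin{theorem}[Zahl]\label{zahl}
Let $0<\delta\le1$. Suppose that $\mathcal F\subseteq\mathcal P$ has at most $r/\delta$ elements in each ball of radius $r\ge\delta$ in $C^D([0,1])$. Then
\[
\Bigl\|\sum_{P\in\mathcal F}\mathbf 1_{\{(u,y)\,:\,|P(u)-y|\le\delta\}}\Bigr\|_{L^p([0,1]\times\R)}\ll_{D,R,\eps}\delta^{-\eps}.
\]
\end{theorem}

We need a version with multiplicities. We identify a polynomial with its vector of coefficients.

\begin{corollary}[Random polynomials]\label{random}
Let $P$ be chosen uniformly from a finite list of elements of $\mathcal P$, with repetitions allowed. Let $0<\delta\le1$, and suppose that $Q(P,r)\le Kr$ for all $r\ge\delta$. Then
\[
\int_0^1\int_\R\bigl(\delta^{-1}\PP(|P(u)-y|\le\delta)\bigr)^p\,dy\,du\ll_{D,R,\eps}K^p\delta^{-\eps}.
\]
\end{corollary}

\begin{proof}
Let the list have length $n$, and put $L=\cl{Kn\delta}$. Since $Kn\delta\ge nQ(P,\delta)\ge1$, we have $L\le2Kn\delta$. Take nested grids of half-open cubes in $\R^{D+1}$, with side lengths $2^i\delta$ for $i\ge0$. Order the list so that the members lying in any one cube are consecutive, and split it into $L$ classes according to position modulo $L$. A cube of side $2^i\delta$ contains at most $2^iL$ members of the list, and hence at most $2^i$ members of each class.

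All norms on $\R^{D+1}$ are equivalent. Thus there is $C=C(D)\ge1$ such that each class has at most $Cr/\delta$ members in any $C^D$ ball of radius $r\ge\delta$. By greedy colouring, each class splits into $O(1)$ sets whose members are more than $2\delta$ apart in the $C^D$ norm. Each of these sets satisfies the hypothesis of Theorem \ref{zahl} with $\delta/C$ in place of $\delta$.

A vertical $\delta$-neighbourhood of a graph is covered by $O(1)$ vertical translates of its $(\delta/C)$-neighbourhood. By Minkowski's inequality, the sum of the indicator functions of all $n$ vertical $\delta$-neighbourhoods has $L^p$ norm $O(L\delta^{-\eps})$. Dividing by $n\delta$ gives the result.
\end{proof}

\section{Non-concentration of Taylor polynomials}\label{jets}

Let $I$ be a compact interval, and let $\varphi(x,\tau)$ be a smooth real function on a neighbourhood of $[1,2]\times I$. Let $X$ be uniformly distributed on $\{n/N:N<n\le2N\}$, and let $X_1,X_2,\dots$ be independent copies of $X$. We study the normalised exponential sum
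\[
f_N(t,\tau)=\E\,e(t\varphi(X,\tau))=\frac1N\sum_{N<n\le2N}e\bigl(t\varphi(n/N,\tau)\bigr).
\]

\begin{definition}[Non-degenerate families]
We say that $\varphi$ is $d$-non-degenerate if
\[
W_{r,j}=\det\bigl(\partial_x^{r+i}\partial_\tau^l\varphi\bigr)_{0\le i,l<j}
\]
is nowhere zero on $[1,2]\times I$, for all $r,j\ge1$ with $r+j-1\le d$.
\end{definition}

\begin{lemma}[Powers are non-degenerate]\label{examples}
If $I$ contains no integer, then $x^\tau$ is $d$-non-degenerate for every $d$. If $I=[0,1]$ and $c\notin\{0,1,\dots,d-1\}$, then $(x+\tau)^c$ is $d$-non-degenerate.
\end{lemma}

\begin{proof}
The determinant $W_{r,j}$ is the Wronskian in $x$ of the functions $\partial_x^r\partial_\tau^l\varphi$ with $0\le l<j$. In the first case, the $l$-th function is $x^{\tau-r}$ times a polynomial in $\log x$ of degree $l$, with leading coefficient $\tau(\tau-1)\cdots(\tau-r+1)\ne0$. The Wronskian is thus a non-zero multiple of a power of $x$. In the second case, the $l$-th function is a non-zero multiple of $(x+\tau)^{c-r-l}$, because $r+l\le d$. The Wronskian of distinct powers of $x+\tau$ is a power of $x+\tau$ times a non-zero Vandermonde determinant.
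\end{proof}

The following lemma treats $j$ derivatives in $\tau$ simultaneously. The number of variables it uses depends only on the precision $N^{-E}$, and not on $j$.

\begin{lemma}[Simultaneous inequalities]\label{simultaneous}
Let $j\ge1$ and $E\ge2j-1$ be integers, let $d=2E$, and suppose that $\varphi$ is $d$-non-degenerate. For $\tau\in I$, put
\[
\Phi(x)=(\varphi,\partial_\tau\varphi,\dots,\partial_\tau^{j-1}\varphi)(x,\tau).
\]
Then
\[
\int_{|\xi|\le N^E}|\E\,e(\xi\cdot\Phi(X))|^{d(d+1)}\,d\xi\ll N^{j(5j-3)/4+\eps}.
\]
\end{lemma}

\begin{proof}
Put $k=d(d+1)/2$ and $\delta=N^{-E}$. Partition the integers in $(N,2N]$ into intervals whose lengths are comparable to $N^{1/2}$. By convexity, it suffices to prove the estimate when $X=x_0+m/N$, where $m$ is uniform on $\{1,\dots,M\}$ and $M\asymp N^{1/2}$. By \eqref{converse}, the integral is then
\begin{equation}\label{probability}
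\ll\delta^{-j}\,\PP\Bigl(\Bigl|\sum_{\nu=1}^k\bigl(\Phi(X_\nu)-\Phi(X_{k+\nu})\bigr)\Bigr|\le\delta\Bigr).
\end{equation}

Let $v_i=\Phi^{(i)}(x_0)/i!$, and let $h_i=\sum_{\nu=1}^k(m_\nu^i-m_{k+\nu}^i)$. Since $(M/N)^{d+1}\ll\delta$, Taylor's theorem shows that the event in \eqref{probability} implies $|L|\ll\delta$, where
\[
L=\sum_{i=1}^dv_i\,\frac{h_i}{N^i}.
\]
The vector $(h_1,\dots,h_d)$ lies in the box defined by $|h_i|\le kM^i$, which has $O(M^k)$ integer points. By Theorem \ref{vmvt}, each point occurs with probability $O(M^{-k+\eps})$. At the cost of a factor $N^\eps$, we may therefore take the $h_i$ to be independent and uniform on the integers in $[-kM^i,kM^i]$. With this distribution, it remains to prove that
\begin{equation}\label{target}
Q(L,\delta)\ll\delta^jN^{j(5j-3)/4}.
\end{equation}

For $1\le r\le d-j+1$, put
\[
L_r=\sum_{i=r}^{r+j-1}v_i\,\frac{h_i}{N^i},\qquad V_r=\prod_{i=r}^{r+j-1}N^{-i/2}.
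\]
The vectors $v_r,\dots,v_{r+j-1}$ are bounded, and their determinant is bounded away from zero by non-degeneracy. Confining $L_r$ to a cube of side $2N^{-r}$ therefore leaves $O(N^{i-r})$ choices for each $h_i$. Hence
\begin{equation}\label{block}
Q(L_r,N^{-r})\ll N^{-rj}/V_r.
\end{equation}
Moreover, $L_r$ takes values in a parallelepiped whose edges have lengths comparable to $N^{-i/2}$, for $r\le i<r+j$. If $\sigma\le N^{-(r+j-1)/2}$, then this parallelepiped is covered by $O(V_r\sigma^{-j})$ cubes of side $\sigma$.

Now let $r_0=2j-1$. For $r\ge r_0$ with $r\equiv r_0\pmod j$, put $S_r=L_{r_0}+L_{r_0+j}+\dots+L_r$. We claim that
\begin{equation}\label{chain}
Q(S_r,N^{-r})\ll N^{-rj}/V_{r_0}.
\end{equation}
For $r=r_0$ this is \eqref{block}. If $r\ge3j-1$, then $\sigma=N^{-(r-j)}$ is at most $N^{-(r+j-1)/2}$. In order that $|S_r-y|\le N^{-r}$, the vector $S_{r-j}$ must lie in a union of $O(V_r\sigma^{-j})$ cubes of side $\sigma$, determined by $y$. By induction, this has probability $O(V_r/V_{r_0})$. Conditioning on $S_{r-j}$ and applying \eqref{block} to the independent vector $L_r$ proves \eqref{chain}.

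Finally, take the least admissible $r\ge E$. Then $r+j-1\le E+2j-2\le d$. The vector $L-S_r$ is independent of $S_r$, and a cube of side $2\delta$ is covered by $O(\delta^jN^{rj})$ cubes of side $N^{-r}$. Thus $Q(L,\delta)\ll\delta^j/V_{r_0}$. Since $1/V_{r_0}=N^{j(5j-3)/4}$, this is \eqref{target}.
\end{proof}

For $j=1$, Lemma \ref{simultaneous} loses a factor $N^{1/2}$. We remove this loss with a pointwise bound.

\begin{lemma}[Pointwise bounds]\label{pointwise}
Let $E\ge3$ be an integer, and suppose that $\varphi$ is $(E+1)$-non-degenerate. Then
\[
f_N(t,\tau)\ll
\begin{cases}
|t|^{-1/2}&\text{if }1\le|t|\le N,\\
N^{\eps-1/(E(E+1))}&\text{if }N\le|t|\le N^E.
\end{cases}
\]
\end{lemma}

\begin{proof}
For $k\le E+1$, the $k$-th derivative of $t\varphi(n/N,\tau)$ in $n$ has size comparable to $\lambda=|t|N^{-k}$. The first bound is the case $k=2$ of Theorem \ref{derivative}. For the second, choose $3\le k\le E+1$ with $N^{-2}\le\lambda\le N^{-1}$. The theorem gives $O(N^{\eps-1/(k(k-1))})$ if $k\ge4$, and $O(N^{\eps-1/9})$ if $k=3$.
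\end{proof}

\begin{proposition}[Non-concentration]\label{nonconcentration}
Let $b\ge2$ be an integer, and suppose that $\varphi$ is $8b$-non-degenerate. Put $m=78b^2$ and $\rho=N^{-b}$. For $\tau\in I$, consider the random polynomial
\[
P(u)=\sum_{l=0}^{b-1}\frac{(\rho u)^l}{l!}\sum_{\nu=1}^m\partial_\tau^l\varphi(X_\nu,\tau).
\]
Then $Q(P,r)\ll N^\eps r$ for all $r\ge N^{-b^2}$.
\end{proposition}

\begin{proof}
We may assume that $r\le1$. Suppose first that $r\ge N^{-4b}$. Applying \eqref{esseen} to the constant coefficient of $P$ gives
\[
Q(P,r)\ll r\int_{|t|\le N^{4b}}|f_N(t,\tau)|^m\,dt.
\]
We use Lemmas \ref{simultaneous} and \ref{pointwise} with $E=4b$ and $j=1$. The range $|t|\le N$ contributes $O(1)$ to the integral. On the remaining range, we have $|f_N|^{2b(4b+1)}\ll N^{-1/2+\eps}$, while the integral of $|f_N|^{8b(8b+1)}$ is $O(N^{1/2+\eps})$. Since
\[
2b(4b+1)+8b(8b+1)=72b^2+10b\le m,
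\]
the whole integral is $O(N^\eps)$, as required.

Now suppose that $r=N^{-a}$ with $4b<a\le b^2$. Put $j=\fl{a/b}-2$, so that
\[
2\le j\le b-2\qquad\text{and}\qquad(j+2)b\le a<(j+3)b.
\]
For $0\le l<j$ we have $r\rho^{-l}\le N^{-3b}$. Prescribing the first $j$ coefficients of $P$ to within $r$ therefore prescribes $\Phi(X_1)+\dots+\Phi(X_m)$ to within $O(N^{-3b})$, where $\Phi$ is as in Lemma \ref{simultaneous}. That lemma applies with $E=3b$, because $3b\ge2j-1$ and $m\ge6b(6b+1)$. Together with \eqref{esseen}, it gives
\[
Q(P,r)\ll N^{-3bj+j(5j-3)/4+\eps}.
\]
For $j\ge2$ we have
\[
(2j-3)b\ge(2j-3)(j+2)\ge j(5j-3)/4.
\]
Hence $3bj-j(5j-3)/4\ge(j+3)b>a$, which completes the proof.
\end{proof}

\section{Proof of Theorem \ref{relations}}\label{inequalities}

We keep the notation of Section \ref{jets}. For an integer $b\ge2$, put
\[
\mathcal M_{N,b}(\tau)=\int_{|t|\le N^{b^2}}|f_N(t,\tau)|^{78b^3}\,dt.
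\]
A neighbourhood of $t=0$ shows that $\mathcal M_{N,b}(\tau)\gg1$. The next theorem says that this is essentially the true size for most $\tau$.

\begin{theorem}[Mean values in one-parameter families]\label{family}
Suppose that $\varphi$ is $8b$-non-degenerate. Uniformly for intervals $J\subseteq I$ of length $N^{-b}$, we have
\[
\frac1{|J|}\int_J\mathcal M_{N,b}(\tau)^{1/(b-1)}\,d\tau\ll N^\eps.
\]
\end{theorem}

\begin{proof}
Put $m=78b^2$, $\rho=N^{-b}$ and $\delta=\rho^b$, and write $J=[\tau_0,\tau_0+\rho]$. For $u\in[0,1]$, let
\[
Y_u=\sum_{\nu=1}^m\varphi(X_\nu,\tau_0+\rho u),\qquad G_u(y)=\delta^{-1}\PP(|Y_u-y|\le\delta/4).
\]
Let $P$ be the polynomial in Proposition \ref{nonconcentration}, formed at $\tau_0$. It has degree at most $D=b-1$ and bounded coefficients. By Taylor's theorem, there is a constant $C\ge1$ such that $|Y_u-P(u)|\le C\delta$. It follows that
\[
G_u(y)\le\delta^{-1}\PP\bigl(|P(u)-y|\le(C+1)\delta\bigr).
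\]
By Proposition \ref{nonconcentration}, we may apply Corollary \ref{random} at scale $(C+1)\delta$, with $K\ll N^\eps$ and $p=b/(b-1)$. We obtain
\begin{equation}\label{lp}
\int_0^1\|G_u\|_p^p\,du\ll N^\eps.
\end{equation}

On the other hand,
\[
\int_\R G_u(y)e(ty)\,dy=f_N(t,\tau_0+\rho u)^m\,\frac{\sin(\pi\delta t/2)}{\pi\delta t}.
\]
The last factor is at least $1/\pi$ when $|t|\le1/\delta$. Since $1<p\le2$, and the conjugate exponent of $p$ is $b$, the Hausdorff--Young inequality gives
\[
\mathcal M_{N,b}(\tau_0+\rho u)=\int_{|t|\le1/\delta}|f_N(t,\tau_0+\rho u)|^{mb}\,dt\ll\|G_u\|_p^b.
\]
Raise this to the power $1/(b-1)$, integrate in $u$, and apply \eqref{lp}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{relations}(i)]
Take $\varphi(x,\tau)=x^\tau$, and let $I$ be a compact interval containing no integer. By Lemma \ref{examples}, Theorem \ref{family} and Markov's inequality, the set of $c\in I$ with $\mathcal M_{N,b}(c)>N^\eps$ has measure $O(N^{-\eps/(2b)})$. This bound is summable as $N$ runs over the powers of $2$. We apply the Borel--Cantelli lemma for countably many choices of $I$, $b$ and $\eps$. It shows that, for almost every $c$, and for all $b\ge2$ and $\eps>0$,
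\begin{equation}\label{typical}
\mathcal M_{N,b}(c)\ll N^\eps\qquad(N=2,4,8,\dots).
\end{equation}

Fix such a $c$, and put $b=\cl{\sqrt a}$. For general $N$, the interval $(N,2N]$ is covered by two intervals $(N',2N']$ with $N'\asymp N$ a power of $2$. It thus suffices to count solutions with $n_i\in(N_i,2N_i]$, where each $N_i\asymp N$ is a power of $2$.

Put $\mu_i=\lambda_i(N_i/N)^c$ and $\delta=K'N^{-a}$. Here $K'\ge K$ is a constant so large that $|\mu_i|/\delta\le N_i^{b^2}$ for every $i$. By \eqref{esseen} and H\"older's inequality, the number of solutions is
\[
\ll N^s\delta\int_{|t|\le1/\delta}\prod_{i=1}^s|f_{N_i}(\mu_it,c)|\,dt
\ll N^s\delta\prod_{i=1}^s\mathcal M_{N_i,b}(c)^{1/s}.
\]
In the last step we used $|f_{N_i}|\le1$ and $s\ge78b^3$. The result follows from \eqref{typical}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{relations}(ii)]
Put $j=\cl{\sqrt{2k}}$, and let $\delta_l=N^{-j-k(j-1-l)}$ for $0\le l<j$. For integers $n_1,\dots,n_{2k}\in(N,4N]$, write
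\[
F(\tau)=\sum_{\nu=1}^k\bigl((n_\nu/N)^\tau-(n_{k+\nu}/N)^\tau\bigr).
\]
We have $j+k(j-1)<3k^{3/2}\le a$. It therefore suffices to show that, for almost every $c$, there are $O(N^{k+\eps})$ tuples with $|F(c)|\le\delta_0$ whenever $N$ is a power of $2$.

Suppose first that $|F^{(l)}(c)|\le\delta_l$ for all $l<j$. Each $\delta_l$ is at most $N^{-j}$. Theorem \ref{decoupling} applies to the curve $(x^c\log^lx)_{0\le l<j}$, by the calculation in Lemma \ref{examples}. So there are $O(N^{k+\eps})$ such tuples for every non-integer $c$.

For any other tuple with $|F(c)|\le\delta_0$, there is some $l\le j-2$ with
\begin{equation}\label{transversal}
|F^{(l)}(c)|\le\delta_l,\qquad|F^{(l+1)}(c)|>\delta_{l+1}.
\end{equation}
By Rolle's theorem, a non-zero linear combination of $2k+1$ real exponentials has at most $2k$ real zeros. For a given tuple, the set of $c$ satisfying \eqref{transversal} is therefore a union of $O(1)$ intervals. Each has length at most $2\delta_l/\delta_{l+1}=2N^{-k}$. Hence the number of tuples satisfying \eqref{transversal} has integral $O(N^k)$ with respect to $c$. Markov's inequality and the Borel--Cantelli lemma finish the proof.
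\end{proof}

\begin{proof}[Proof of Corollary \ref{energy}]
The case $k=1$ is trivial. Otherwise, split the sum into $O(\log N)$ dyadic pieces and apply Minkowski's inequality. By orthogonality, the $2k$-th moment of a piece contained in $(N',2N']$ is at most the number of solutions in that interval to
\[
|n_1^c+\dots+n_k^c-m_1^c-\dots-m_k^c|\le k.
\]
Now apply Theorem \ref{relations} with $a=c$ and $K=k$.
\end{proof}

\section{Proof of Theorem \ref{waring}}\label{circle}

The passage from a mean value estimate to the asymptotic formula is classical; compare \cite{Des,AZ}. We give the details in a form that also covers shifted powers. Fix $c>1$ and $\theta\in[0,1]$. For $B$ a power of $2$, put
\[
w(\beta)=\sum_{x\le B}e\bigl(\beta(x+\theta)^c\bigr),\qquad g(\alpha)=\sum_{x\le B}e\bigl(\alpha\fl{(x+\theta)^c}\bigr).
\]

\begin{proposition}[Circle method]\label{method}
Let $k\ge c$ be an integer. Suppose that
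\begin{equation}\label{hua}
\int_0^1|g(\alpha)|^{2k}\,d\alpha\ll B^{2k-c+\eps},
\end{equation}
and that, for some $\kappa\in(0,1]$,
\begin{equation}\label{weyl}
w(\beta)\ll B^{1-\kappa}\qquad(B^{1/2-c}\le|\beta|\le B^\kappa).
\end{equation}
Then, for $s>2k$, the number of solutions in positive integers to $\sum_{i=1}^s\fl{(x_i+\theta)^c}=n$ is given by the right-hand side of \eqref{asymptotic}.
\end{proposition}

\begin{proof}
Let $B$ be the least power of $2$ with $B^c>n+1$. The number of solutions is
\[
\int_{-1/2}^{1/2}g(\alpha)^se(-\alpha n)\,d\alpha.
\]

Suppose first that $B^{1/2-c}\le|\alpha|\le1/2$. Put $\psi(u)=e(-\alpha(u-\fl u))$, so that $e(\alpha\fl u)=e(\alpha u)\psi(u)$. Let $H=\fl{B^{\kappa/2}}$, and let
\[
\psi_H(u)=\sum_{|h|<H}c_he(hu)
\]
be the Fej\'er mean of $\psi$. Then $|c_h|\le1$ and $|\psi_H|\le1$. The function $\psi$ is uniformly Lipschitz between consecutive integers, and the Fej\'er kernel has mass $O(H^{-1/2})$ outside $[-H^{-1/2},H^{-1/2}]$. Hence $\psi(u)-\psi_H(u)\ll H^{-1/2}$ whenever $\|u\|>H^{-1/2}$.

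By the Erd\H{o}s--Tur\'an inequality and \eqref{weyl}, there are $O(BH^{-1/2})$ integers $x\le B$ with $\|(x+\theta)^c\|\le H^{-1/2}$. Using \eqref{weyl} once more, we find that
\[
g(\alpha)=\sum_{|h|<H}c_hw(\alpha+h)+O(BH^{-1/2})\ll B^{1-\kappa/4}.
\]
By \eqref{hua}, these $\alpha$ contribute $O(B^{s-c-\kappa/4+\eps})$.

Now suppose that $|\alpha|\le B^{1/2-c}$, and put
\[
v(\alpha)=\int_0^Be(\alpha y^c)\,dy\ll B(1+B^c|\alpha|)^{-1/c}.
\]
For $x-1\le y\le x\le B$ we have $\fl{(x+\theta)^c}-y^c\ll B^{c-1}$. Thus $g(\alpha)=v(\alpha)+O(B^{1/2})$. Since $s\ge2c+1$, replacing $g$ by $v$ introduces an error $O(B^{s-c-1/2})$. Extending the integral to $\R$ introduces an error of the same size. Finally, because $n<B^c$, Fourier inversion and Dirichlet's integral give
\[
\int_\R v(\alpha)^se(-\alpha n)\,d\alpha=\frac{\Gamma(1+1/c)^s}{\Gamma(s/c)}\,n^{s/c-1}.
\]
The proposition follows, as $B^c\asymp n$.
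\end{proof}

\begin{lemma}[Non-integer exponents]\label{noninteger}
If $c$ is not an integer, then \eqref{weyl} holds for every $\theta\in[0,1]$, with some $\kappa>0$.
\end{lemma}

\begin{proof}
Let $B^{1/2-c}\le|\beta|\le B$, and take $\varphi(x,\tau)=(x+\tau)^c$. The part of $w(\beta)$ with $N<x\le2N$ equals $Nf_N(\beta N^c,\theta/N)$. The dyadic ranges with $N\le B^{1-1/(4c)}$ contribute $O(B^{1-1/(4c)})$. In the other ranges we have
\[
B^{1/4}\le|\beta N^c|\le N^{c+2}.
\]
Lemmas \ref{examples} and \ref{pointwise}, with $E=\cl c+2$, then save a positive power of $B$.
\end{proof}

To prove Theorem \ref{waring}, take $\theta=0$ and $k=39\cl{\sqrt c}^3$. For almost every $c>1$, Corollary \ref{energy} gives \eqref{hua}, and Lemma \ref{noninteger} gives \eqref{weyl}. Proposition \ref{method} now yields \eqref{asymptotic} for all $s>78\cl{\sqrt c}^3$. \qed

\section{Shifted powers}\label{shifted}

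We finish by proving Theorem \ref{shifts}. Put $b=\cl{\sqrt c}$ and $k=39b^3$, and take $\varphi(x,\tau)=(x+\tau)^c$ with $I=[0,1]$. If $c$ is an integer, then $c\ge72$, which implies $c\ge8b$. So $\varphi$ is $8b$-non-degenerate in all cases, by Lemma \ref{examples}.

\begin{lemma}[Mean values for typical shifts]\label{shiftmean}
The estimate \eqref{hua} holds for almost every $\theta\in[0,1]$.
\end{lemma}

\begin{proof}
The interval $[0,1/N]$ is a union of $N^{b-1}$ intervals of length $N^{-b}$. Theorem \ref{family} therefore gives
\[
\int_0^1\mathcal M_{N,b}(\theta/N)^{1/(b-1)}\,d\theta\ll N^\eps.
\]
By Markov's inequality and the Borel--Cantelli lemma, almost every $\theta$ satisfies $\mathcal M_{N,b}(\theta/N)\ll N^\eps$ as $N$ runs over the powers of $2$. For such $\theta$, apply \eqref{esseen} with $\delta=kN^{-c}\ge N^{-b^2}$. It shows that
\[
\Bigl|\sum_{\nu=1}^k\bigl((n_\nu+\theta)^c-(n_{k+\nu}+\theta)^c\bigr)\Bigr|\le k
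\]
has $O(N^{2k-c+\eps})$ solutions in $(N,2N]$. We obtain \eqref{hua} by dyadic decomposition, as in the proof of Corollary \ref{energy}.
\end{proof}

\begin{lemma}[Integer exponents]\label{integer}
If $c\ge2$ is an integer, then \eqref{weyl} holds for almost every $\theta\in[0,1]$, with some $\kappa>0$.
\end{lemma}

\begin{proof}
We use the following form of Weyl's inequality \cite[Proposition 4.3]{GT}. There is a constant $C=C(c)$ such that, if $B$ is large and
\[
\Bigl|\sum_{x\le B}e(\alpha_cx^c+\dots+\alpha_1x+\alpha_0)\Bigr|\ge B^{1-\kappa},
\]
then some positive integer $q\ll B^{C\kappa}$ satisfies $\|q\alpha_i\|\ll B^{C\kappa-i}$ for $1\le i\le c$.

Almost every $\theta$ satisfies $\|h\theta\|\gg h^{-2}$ for all non-zero integers $h$. Fix such a $\theta$, and choose $\kappa>0$ with $(3C+2)\kappa<1$. Suppose that $B$ is large, that $B^{1/2-c}\le|\beta|\le B^\kappa$, and that $|w(\beta)|\ge B^{1-\kappa}$. The two leading coefficients of the phase are $\beta$ and $c\theta\beta$.

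Let $h$ be the integer nearest to $q\beta$. Then $h\ne0$, since $|q\beta|\ge B^{1/2-c}$ and $C\kappa<1/2$. Also $|h|\ll B^{(C+1)\kappa}$. Consequently
\[
B^{-2(C+1)\kappa}\ll\|ch\theta\|\le\|qc\theta\beta\|+c\|q\beta\|\ll B^{C\kappa-1},
\]
which is impossible for large $B$.
\end{proof}

By Lemmas \ref{noninteger}, \ref{shiftmean} and \ref{integer}, both hypotheses of Proposition \ref{method} hold for almost every $\theta$. This proves Theorem \ref{shifts}. \qed

\end{document}
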